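\documentclass{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}

\title{Rational and Totally Real Points on Atkin-Lehner Quotients of Modular Curves of Large Prime Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the number of points of small degree on $X_0^+(N)$ independently of the prime level $N$. For large $N$ there are at most three exceptional rational points, and at most two unless $N$ lies in a set with $O(\log\log x)$ elements up to $x$. For every $d$ and all large $N$, the number of totally real points of degree at most $d$ is bounded in terms of $d$ alone. Over arbitrary fields of bounded degree, all but boundedly many exceptional points have integral $j$-invariants of height $N^{1/2+o(1)}$.

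\emph{Keywords:} Rational points; modular curves; heights; $G$-functions

\emph{2020 Mathematics subject classification:} 14G05 (primary); 11G18; 11G50
\end{abstract}

\section{Introduction}

Let $N$ be a prime and let $X_0^+(N)=X_0(N)/w$, where $w$ is the Fricke involution. Away from the cusp, a point of this curve is an unordered pair of elliptic curves joined by an isogeny of degree $N$. We call an algebraic point \emph{exceptional} if it is neither the cusp nor a CM point. Its \emph{height} is the smaller of the logarithmic Weil heights of its two $j$-invariants. Elkies \cite{Elk} expects that no rational point is exceptional once $N$ is large.

Quadratic Chabauty has determined the rational points in genus $2$ and $3$ (see \cite{BDMTV}) and, in the work of Ad\v{z}aga, Arul, Beneish, Chen, Chidambaram, Keller and Wen \cite{AABCCKW}, for the sixteen prime levels of genus $4$, $5$ and $6$. Arul and M\"uller \cite{AM} then completed the proof of Galbraith's conjecture. See \cite{ADK,AHS} for recent work on Atkin-Lehner quotients. Less is known as the level grows. Bilu, Parent and Rebolledo \cite{BPR} treat proper prime powers, and Parent \cite{Par} conditionally bounds the heights of those quadratic points of $X_0(N)$ that do not lie over $X_0^+(N)(\Q)$. Both use quotients of rank zero, which the Jacobian of $X_0^+(N)$ is not expected to have. Dogra and Le Fourn \cite{DL} use quotients of analytic rank one to show that quadratic Chabauty applies at every prime level of genus at least $2$. The bounds for the number of points that come from Chabauty methods or from \cite{DGH} grow with $N$.

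We also use the newforms of analytic rank one, but with real heights, and we use a positive proportion of all newforms at once. Our main results are the following.

\begin{theorem}\label{thm:Q}
For every sufficiently large prime $N$, the curve $X_0^+(N)$ has at most three exceptional rational points. The number of primes $N\le x$ for which it has more than two is $O(\log\log x)$.
\end{theorem}

\begin{theorem}\label{thm:real}
For every $d$ there are $C(d)$ and $N_0(d)$ such that, for all primes $N\ge N_0(d)$, the curve $X_0^+(N)$ has at most $C(d)$ totally real points of degree at most $d$.
\end{theorem}

Theorem \ref{thm:real} counts the points over all totally real fields of degree at most $d$ together. For arbitrary fields we prove the following.

\begin{theorem}\label{thm:large}
Fix $d$ and $\delta>0$. For all large primes $N$, all but at most $C(d,\delta)$ exceptional points of degree at most $d$ on $X_0^+(N)$ have integral $j$-invariants and height at most $N^{1/2+\delta}$. One can take $C(1,\delta)=2$.
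\end{theorem}

The exponent $1/2$ matches the lower bound given by the isogeny theorem. We do not prove Elkies' conjecture: our arguments compare points with each other, and cannot exclude a single one. We have not computed the thresholds for $N$, so the theorems do not decide any particular level.

Section \ref{sec:heights} sets up the height estimates and Section \ref{sec:strategy} outlines the argument. Sections \ref{sec:large} and \ref{sec:small} treat points of large and of small height. Section \ref{sec:results} deduces the theorems.

\section{Overview of heights on $X_0(N)$: theory and estimates}\label{sec:heights}

Fix $d$ and $0<\delta\le 1/100$, and let $N$ be large. Implied constants may depend on $d$ and $\delta$. We write $A\lesssim B$ or $A=\tilde O(B)$ if $|A|\ll_\varepsilon N^\varepsilon B$ for all $\varepsilon>0$.

Let $X=X_0(N)$, with genus $g\sim N/12$ and Jacobian $J$. By \cite{Rib}, $\operatorname{End}(J_{\overline\Q})\otimes\R$ is the algebra of real functions $\phi$ on the set of the $g$ newforms of weight $2$ and level $N$. Put
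\[
\Tr\phi=\sum_f\phi(f),\qquad \E\phi=\Tr\phi/g,\qquad \|\phi\|^2=\E\phi^2,\qquad 1_+=(1+w)/2.
\]
We identify a point $x$ with the class of $x-\infty$ in $J(\overline\Q)\otimes\R$, where both cusps are zero. The N\'eron--Tate pairing, normalized as minus the intersection pairing, decomposes as $\langle x,\phi y\rangle=\sum_f\phi(f)\langle x,y\rangle_f$. Write $|x|^2=\langle x,x\rangle$, and let $h(x)$ be the Weil height of $j(x)$.

We use two results throughout.
\begin{itemize}
\item[(I)] An isogeny of degree $m$ changes $h(j)$ by $O(\log 2m)$ \cite{Paz}. If two non-CM curves with $j$-invariants of bounded degree are joined by a cyclic isogeny of degree $m$, then $m\ll(1+h(j))^2$ \cite[Th\'eor\`eme 1.4]{GR}.
\item[(R)] Let $\mathcal R$ be the set of $f$ for which $L(f,s)$ has a simple zero at $s=1$. For $f\in\mathcal R$, the $f$-component of $J(\Q)\otimes\R$ is a line \cite{GZ,KL}. Kowalski and Michel \cite{KM} prove that $\E1_{\mathcal R}\ge 19/54-o(1)$. Their mollified moments in natural average \cite[\S3]{KM} give real numbers $c_m\lesssim1$ such that
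\[
W(f)=1_+(f)L'(f,1)\sum_{m\le N^{1/4}}c_m\frac{a_m(f)}m\quad\text{satisfies}\quad \E W=1,\quad\|W\|\ll1.
\]
The function $W$ vanishes outside $\mathcal R$.
\end{itemize}

\subsection{Green functions}

We use Zhang's adelic intersection theory \cite{Zh93,Zh95}, with sums over places normalized absolutely. Let $\bar\xi=\frac1{N+1}j^*\overline{\mathcal O}(1)$, with the standard metrics at finite places and the Fubini--Study metric at infinity. It is nef, of degree $1$, and $\bar\xi^2\ll1/N$. Let $\mu_v$ be its curvature, and put
\[
A_x=2g\,h_{\bar\xi}(x)=\tfrac{2g}{N+1}\,h(x)+O(1).
\]
Let $\bar{\mathcal P}_\phi$ be the canonically metrized Poincar\'e bundle on $X\times X$ whose height is $\langle x,\phi y\rangle$. Its restriction $\bar\Theta_\phi$ to the diagonal has degree $2\Tr\phi$. Let $-b_\phi$ be the class of $\Theta_\phi$ in $J(\Q)\otimes\R$, and let $\beta_v=c_1(\bar\Theta_1)_v$. Canonical metrics on nef classes are semipositive. Hence $\pm c_1(\bar{\mathcal P}_\phi)\le\|\phi\|_\infty(\pi_1^*\beta+\pi_2^*\beta)$ on every curve in $X\times X$.

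For finite $v\nmid N$, the skeleton $\Gamma_v$ of $X$ is a point. For $v\mid N$, it consists of two vertices joined by $g+1$ edges of length at most $3\log N$. In both cases $\mu_v$ lives on the vertices, $\beta_v$ lives on $\Gamma_v$, and $|j|_v\le1$ on $\Gamma_v$. For $v\mid N$ the measure $\beta_v$ has mass at most $2$ on each edge and none at the vertices \cite{Zh93}. For $v\mid\infty$ it is at most an absolute constant times the hyperbolic area \cite{JK}.

Define $G_v$ by $-dd^cG_v(x,\cdot)=\delta_x-\mu_v$ and $\int G_v(x,\cdot)\mu_v=0$.

\begin{lemma}\label{lem:green}
For distinct non-cuspidal $x,y$,
\[
\sum_vG_v(x,y)\ge-O\Big(\frac{\log N}N\Big),\qquad \sum_v\int|G_v(x,\cdot)|\,\beta_v\lesssim\log(2+h(x)).
\]
For $v\mid\infty$ we have $G_v(x,y)\le-\log\operatorname{dist}(j(x),j(y))+O(1)$, for the chordal distance.
\end{lemma}

\begin{proof}
For finite $v$, the function $G_v$ is the Green function of $\Gamma_v$ plus a non-negative term, which vanishes unless both arguments lie in the same component of the complement of $\Gamma_v$. For $v\mid N$ the resistance between the two vertices is $O(\log N/N)$. So the Green function of $\Gamma_v$ is $O(\log N/N)$ plus, when both arguments lie on one edge, a term in $[0,\log N]$. This handles the finite places.

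For $v\mid\infty$ put $\nu=(N+1)\mu$. Let $u_1\ge0$ solve $(-dd^c+\nu)u_1(x,\cdot)=\delta_x$. It is the kernel of a symmetric Markov operator on $L^2(\nu)$. Let $u_k$ be the kernel of its $k$-th power. The measure $\nu$ is at most a constant times the hyperbolic area. So by Selberg's spectral gap, the operator has norm at most an absolute $\rho<1$ on functions of mean zero.

Summing $u_k(x,\cdot)$ over the fibres of $j$ gives the corresponding kernel $u_k^0$ of level one. Hence $0\le u_k\le u_k^0$ and $\int u_1(x,\cdot)^2\nu\ll1$. It follows that
\[
G=\sum_{k\ge1}\Big(u_k-\frac1{N+1}\Big),\qquad \Big|u_k-\frac1{N+1}\Big|\ll\rho^k\quad(k\ge2).
\]
This gives the upper bound for $G$. Cutting the sum at a large multiple of $\log N$ gives the lower bound. It also gives the integral bound, because the hyperbolic integral of $u_k^0(j,\cdot)$ is $O(\log(2+\log^+|j|))$.
\end{proof}

Part (b) below is a form of Mumford's inequality \cite{Mum}.

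\begin{proposition}\label{prop:heights}
Let $x\ne y$ be non-cuspidal points.
\begin{itemize}
\item[(a)] $\bar\xi\cdot\bar\Theta_\phi=\Tr(\omega\phi)$ for a function $\omega$ with $0\le\omega\lesssim1/N$.
\item[(b)] $\langle x,y\rangle\le O\big((h(x)+h(y)+\log N)/N\big)$.
\item[(c)] $\langle x,\phi x\rangle=A_x\E\phi+\langle x,b_\phi\rangle+\tilde O\big(\|\phi\|_\infty\log(2+h(x))\big)$.
\item[(d)] $|b_1|\lesssim1$ and $|x|^2=A_x+\tilde O(\sqrt{1+A_x})$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Compute with the section of $j^*\mathcal O(1)$ that vanishes at the cusps. Only the infinite place contributes, and $(N+1)\omega(f)$ is the mean of $\log(1+|j|^2)$ for the measure $|f|^2dx\,dy/(f,f)$. The two cuspidal regions contribute
\[
\ll\frac1{(f,f)}\int_{1/N}^\infty Ny\sum_na_n(f)^2e^{-4\pi ny}\,dy\lesssim\frac N{(f,f)}\lesssim1,
\]
by \cite{HL}. The rest contributes $O(1)$.

(b) Let $\hat x=(x,G(x,\cdot))$. Then $\hat x-\bar\xi$ is flat, so the Faltings--Hriljac formula gives
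\begin{equation}\label{eq:FH}
\langle x,y\rangle=h_{\bar\xi}(x)+h_{\bar\xi}(y)-\bar\xi^2-\hat x\cdot\hat y,
\end{equation}
also when $x=y$. For $x\neq y$ we have $\hat x\cdot\hat y=\sum_vG_v(x,y)$.

(c) Expand $(\bar\Theta_\phi-2\Tr\phi\cdot\bar\xi)\cdot(\hat x-\bar\xi)=\langle b_\phi,x\rangle$, and use (a) and Lemma \ref{lem:green}.

(d) The class $b_1=-K_X$ is the sum of the at most four elliptic points, with coefficients $1/2$ or $2/3$. For such a point $e$, parts (b) and (c) give $|e|^2\le\frac23|e|^2+\tilde O(1)$. So $|b_1|\lesssim1$. Now take $\phi=1$ in (c).
\end{proof}

\subsection{Hecke curves}

For $n$ prime to $N$, let $H_n\subset X\times X$ be the correspondence given by cyclic $n$-isogenies. The \emph{Hecke curves} are the $H_n$ and the $wH_n$. Both have degree $n\prod_{\ell\mid n}(1+1/\ell)$ over each factor. For formal real combinations $S=\sum s_HH$ put
\[
\deg S=\sum|s_H|\deg H,\qquad [S,S']=\sum s_Hs'_H\deg H,\qquad [S]=[S,S]^{1/2}.
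\]
Call $S$ \emph{effective} if all $s_H\ge0$. Call it \emph{thin} if the degrees of the curves in its support have sum $O(N^{1-\delta/4})$. Put $\eta=N^{-\delta/9}$.

\begin{lemma}\label{lem:thin}
If $S,S'$ are thin, then $\E(SS')=[S,S']+O(\eta[S][S'])$ and $\|S\|_\infty+|b_S|\lesssim N^{1/4}[S]$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\deg S\ll N^{1/2-\delta/8}[S],\qquad\sum|s_H|\lesssim[S],\qquad\Big(\sum|s_H|\sqrt{\deg H}\Big)^2\lesssim[S]\deg S.
\end{equation}
With the Ramanujan bound, this gives the estimate for $\|S\|_\infty$.

For $H\ne H_1$, the class $b_H$ is that of the fixed divisor of $H$, which has degree $2\deg H-2\Tr H$. The non-cuspidal fixed points of $H_n$ come from cyclic endomorphisms of degree $n$. Those of $wH_n$ come from cyclic endomorphisms of degree $nN$ whose trace is divisible by $N$. The Eichler--Selberg count of fixed points thus gives $|\Tr H|\lesssim n+\sqrt{nN}$ for $n<N^2/4$. The product $H_nH_{n'}$ is a combination of the $H_{nn'/e^2}$, for $e\mid(n,n')$, with coefficients $\lesssim e$. The coefficient of $H_1$ in $HH'$ is $[H,H']$. So
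\[
\E(HH')=[H,H']+\tilde O\big(nn'/N+\sqrt{nn'/N}\big),
\]
and \eqref{eq:CS} gives the first claim.

For $b_S$ we may assume that $S$ is effective and involves only curves $H_n$ with $n>1$, or only curves $wH_n$. Write $b_S=\sum c(z)z$ as a sum over CM points. Proposition \ref{prop:heights} gives
\[
|b_S|^2\lesssim\sum c(z)^2(1+h(z))+\frac1N\Big(\sum c(z)(1+h(z))\Big)^2.
\]
The sum of $1+h(j)$ over the singular moduli of discriminant $D$ is $O(|D|^{1/2+\varepsilon})$. In the first case, $c(z)\lesssim\sum s_H$ and $\sum c(z)(1+h(z))\lesssim\deg S$. In the second case $n<N/4$, so the endomorphism is $\pm\sqrt{-nN}$. It is primitive, so $z$ determines $n$. The two terms are then $\lesssim\sum s_H^2\sqrt{nN}$ and $\lesssim(\sum s_H\sqrt n)^2$. In both cases \eqref{eq:CS} gives $|b_S|^2\lesssim\sqrt N[S]^2$.
\end{proof}

A non-cuspidal, non-CM point $x\in X$ is \emph{large} if it has degree at most $2d$ and $h(x)>N^{1/2+\delta}$. For large $x,y$ put
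\[
\gamma_{xy}(f)=\frac{g\,\langle x,y\rangle_f}{\sqrt{A_xA_y}},\qquad\text{so that}\qquad\E(\gamma_{xy}\phi)=\frac{\langle x,\phi y\rangle}{\sqrt{A_xA_y}}.
\]
For divisors put $(D,D')=\sum_uD(u)D'(u)$. Let $S,S'$ be effective and involve only $n<N$. Applying (I) and Proposition \ref{prop:heights}(b),(d) to the points of $Sx$ and $S'y$ gives
\begin{equation}\label{eq:mumford}
\E(\gamma_{xy}SS')\le(1+O(N^{-1/5}))\,(Sx,S'y)+O\Big(\frac{\deg S\deg S'}N\cdot\frac{A_x+A_y}{\sqrt{A_xA_y}}\Big).
\end{equation}
This inequality does not use the bound on the degrees of $x$ and $y$.

At most one Hecke curve $H$ contains $(x,y)$. Define the \emph{distance} $m(x,y)$ to be $\deg H$, or $\infty$ if there is none. The Hecke orbit of $x$ consists of two copies of a restricted product of regular trees. On $\ell^2$ of this orbit, $H/\deg H$ has norm
\[
\lambda(H)=\prod_{\ell^k\|n}\ell^{-k/2}\Big(1+k\,\frac{\ell-1}{\ell+1}\Big).
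\]
This number also bounds $|H(f)|/\deg H$. It is at most $2\sqrt2/3$ for $n>1$, and tends to $0$ as $n\to\infty$. We have $(Sx,S'x)=[S,S']$. For $y\in Hx$, the symmetry of the trees gives
\begin{equation}\label{eq:tree}
(Sx,S'y)=(Sx,S'Hx)/\deg H\le\lambda(H)[S][S'].
\end{equation}

\section{Overview of strategy}\label{sec:strategy}

Call an exceptional point of degree at most $d$ on $X_0^+(N)$ \emph{large} if both its lifts are large, and \emph{small} otherwise.

For large $x,y$ we show that $\gamma_{xy}$ is close to a thin combination of Hecke curves. This is a version of Vojta's inequality \cite{Voj} twisted by all endomorphisms of $J$. We prove it by applying the Hodge index theorem on an auxiliary curve through $(x,y)$, in the spirit of the method of Demjanenko and Manin. For distant points, \eqref{eq:mumford} forces the coefficients of the combination to be essentially negative, and this yields a Bessel inequality. By (R), however, the traces of any two points are proportional at every $f\in\mathcal R$. These two facts are compatible for only boundedly many points.

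A small totally real point gives two isogenous curves whose $j$-invariants are both huge in one embedding. The isogeny then expresses $1/\pi$ in terms of values of hypergeometric $G$-functions. With two points we can eliminate $\pi$, an idea due to Andr\'e \cite{An89} (see also \cite{DO}). The resulting relation involves four independent arguments, so the one-variable theory of $G$-functions does not apply. Its coefficients have controlled height, and we treat it by combining the methods of Runge and Siegel.

\section{Points of large height}\label{sec:large}

\begin{lemma}\label{lem:corr}
An irreducible curve $C\subset X\times X$ that is not a fibre, and has degree at most $N/1000$ over both factors, is a Hecke curve.
\end{lemma}

\begin{proof}
The endomorphism defined by $C$ commutes with $T_2$. So for any points $u,u'$, the divisors $T_2C(u)+CT_2(u')$ and $T_2C(u')+CT_2(u)$ are linearly equivalent. Their degree is below the gonality of $X$, which is at least $N/120$ \cite{Abr}, so they are equal. Neither $T_2C$ nor $CT_2$ contains a fibre, and hence $T_2C=CT_2$ as correspondences. The support of $C(\infty)$ is then finite and stable under $T_2$, so it is cuspidal. Replacing $C$ by $wC$ if necessary, we may assume that $(\infty,\infty)\in C$.

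The branches of $C$ at this point form a finite set of functions, taken modulo $\Z$, of the form
\[
\varphi(\tau)=\alpha\tau+\alpha_0+\sum_{r>0}c_re^{2\pi ir\tau},\qquad\alpha\in\Q_{>0}.
\]
Up to a rational constant, $\varphi(\tau/2)$ equals $2\varphi'(\tau)$ or $\varphi'(\tau)/2$ for some branch $\varphi'$. So there is no least exponent $r$ occurring among the branches, and all $c_r$ vanish. Similarly, $2\varphi(\tau)$ equals $\varphi'(2\tau)$ or $\varphi'(\tau/2)$ up to a rational constant. So the classes of the $\alpha_0$ form a finite subset of $\C/\Q$ that is stable under doubling, and they vanish.

Thus $\varphi(\tau)=(a\tau+b)/e$ with coprime integers $a,b,e$. If $N^2\mid ae$, projecting to $X(1)^2$ shows that $C$ has degree at least $N$. If $N\,\|\,ae$, the branch is ramified to order at least $N$ over one factor. So $N\nmid ae$ and $C=H_{ae}$.
\end{proof}

\begin{proposition}\label{prop:vojta}
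Let $x,y$ be large, possibly equal, with $A_x\le A_y$. There is a set $\mathcal H$ of Hecke curves with
\[
\sum_{H\in\mathcal H}\deg H\ll N^{1-\delta/4}A_x/A_y
\]
such that $\gamma_{xy}$ is within $O(\eta)$ of the span of $\mathcal H$ in the norm $\|\cdot\|$.
\end{proposition}

\begin{proof}
\emph{Step 1: discs.} At each place $v$ choose an open disc around $x$. For finite $v$, take the component of the complement of $\Gamma_v$. For infinite $v$, take the sheet above
\[
|j-j(x)|<N^{-3}\min(1,|j(x)|,|j(x)-1728|).
\]
Identify it with the unit disc by a coordinate $z_v$ that vanishes at $x$. Let $g_{x,v}$ be $-\log|z_v|$ on the disc and $0$ elsewhere. Let $\alpha_x$ be the arithmetic degree of the cotangent line at $x$ for the norms $|dz_v|=1$. Then
\begin{equation}\label{eq:discs}
\sum_v\int g_{x,v}\,(\mu_v+\beta_v)\ll N^{-6},\qquad\alpha_x\ll A_x.
\end{equation}
In the first sum only infinite places contribute. There $\mu$ and $\beta$ have bounded density near the centre of the disc that is $N^3$ times larger. For the second bound, write $\alpha_x=-\hat x^2+\sum_v(G_v(x,\cdot)-g_{x,v})(x)$, and use \eqref{eq:FH}, Lemma \ref{lem:green} and Proposition \ref{prop:heights}(d). Make the same choices for $y$.

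\emph{Step 2: an auxiliary curve.} Put $\kappa_0=N^{-1/2-\delta/4}$ and $K=N^{\delta/4}$. Take multiples $a\ge b$ of $N+1$ with $aA_x\asymp bA_y$, very large in terms of $N,x,y$. Put
\[
U=\sqrt{abA_xA_y},\qquad\bar L=a\,\pi_1^*\bar\xi+b\,\pi_2^*\bar\xi.
\]
Then $h_{\bar L}(x,y)\ll U/N$. The functions $j^r(j\circ w)^{r'}$ with $0\le r'\le N$ and $0\le r\le a/(N+1)-N^2$ are independent sections of $a\xi$. They have norm at most $1$ at finite places and $O_N(1)$ at infinity. Taking products gives $(1+o(1))ab$ sections of $L$.

We seek an integer combination $s\neq0$ of them whose Taylor coefficients at $(x,y)$ vanish for $i_1/a+i_2/b<\kappa_0$. These are $O(\kappa_0^2ab)$ linear conditions. To bound the height of the space of conditions, use at each $v$ the coordinates $z_v$, and a trivialization of $L$ on the product of the discs. This trivialization can be chosen of norm $1$ for finite $v$ and of norm $e^{O(a/N)}$ for infinite $v$. The changes of basis are triangular. So Cauchy's estimate bounds the height by
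\[
\sum_{i_1,i_2}\big(i_1\alpha_x+i_2\alpha_y+h_{\bar L}(x,y)+O(a/N)\big)\le O(\kappa_0^3abU).
\]
Adding the conjugate conditions multiplies the dimension and the height by at most $4d^2$. Siegel's lemma \cite{BV} now gives $s$ with coefficients of logarithmic size $O(\kappa_0^3U)$. Let $\kappa\ge\kappa_0$ be the least value of $i_1/a+i_2/b$ on its non-zero Taylor coefficients.

Take the normalized blow-up of the ideal $(z_1^a,z_2^b)$ at $(x,y)$. Give its exceptional divisor $Z$ the Green functions $g_Z=\min(a\,\pi_1^*g_x,\,b\,\pi_2^*g_y)$. The strict transform of $\operatorname{div}s$ is $C=\operatorname{div}s-\kappa Z$. By the weighted Schwarz lemma, there is a constant $0\le c\ll\kappa_0^3U$ at infinity such that
\[
\bar L+c-\kappa\bar Z\sim(C,g_C),\qquad g_C\ge0.
\]

\emph{Step 3: the components of $C$.} Write $C=\sum m_iC_i$ over $\overline\Q$. Let $d_i,d_i'$ be the degrees of $C_i$ over the two factors, and let $S_i$ be the endomorphism it defines. Put $n_i=L\cdot C_i=ad_i+bd'_i$ and $e_i=Z\cdot C_i$. Then
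\[
\sum m_in_i=2ab,\qquad\sum m_ie_i=\kappa ab,\qquad0\le e_i\le n_i.
\]
Call $C_i$ \emph{heavy} if $m_i>Ka/g$, and \emph{light} otherwise. The heavy components satisfy $\sum n_i\le2bg/K$. By Lemma \ref{lem:corr}, they are fibres or Hecke curves. Let $\mathcal H$ be the set of these Hecke curves. The sum of their degrees is at most $2bg/(aK)$, as required.

Let $\phi$ be orthogonal to $\mathcal H$ with $\|\phi\|=1$, and put $\varrho=\E(\gamma_{xy}\phi)$. It suffices to prove that $\varrho\le\tilde O(N^{-\delta/4})$. Put
\[
\bar D=\sqrt{ab}\,\bar{\mathcal P}_\phi,\qquad p_i=D\cdot C_i=2\sqrt{ab}\Tr(\phi S_i),\qquad p'_i=N\sqrt{ab}\Tr(\omega\phi S_i).
\]
Then $h_{\bar D}(x,y)=\varrho U$, and $p_i=0$ for heavy $C_i$.

Distinct curves in $X\times X$ meet non-negatively. Together with the adjunction and Riemann--Hurwitz formulas, this gives
\[
\Tr(S_iS_k)\le\frac{n_in_k}{2ab}\quad(i\ne k),\qquad\Tr S_i^2\le d_id'_i+g\min(d_i,d'_i)\le\frac{n_i^2}{2ab}+\frac{gn_i}a.
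\]
In particular $\Tr S_i^2\le(g+1)d_id_i'$, so $|p_i|,|p'_i|\lesssim Nn_i$. Now sum over the light components for which $p_i$ has a given sign. Put $u_i=m_i|p_i|/n_i$ and $\Sigma=\sum u_i|p_i|$. By Cauchy--Schwarz,
\[
\Tr\Big(\sum u_iS_i\Big)^2\le\frac{(\sum u_in_i)^2}{2ab}+\frac ga\sum u_i^2n_i\le(1+K)\Sigma.
\]
Since $\Sigma=2\sqrt{ab}\,|\Tr(\phi\sum u_iS_i)|$, we get $\Sigma\le4abg(1+K)$. The same argument applies to $N\omega\phi$. Thus
\begin{equation}\label{eq:light}
\sum_{\text{light}}m_i(p_i^2+p_i'^2)/n_i\lesssim abNK.
\end{equation}

\emph{Step 4: arithmetic intersections.} The measure $c_1(\bar D)^2$ is non-positive at every place. At infinity, $c_1(\bar D)$ has only terms $dz_1\wedge d\bar z_2$ and their conjugates. At a good place the measure is a point mass of weight $D^2=-2abg$. Above $N$ the reduction of $J$ is toric. There the measure lives on the products of two edges, and its density is a positive multiple of the Hessian determinant of a bilinear form \cite[\S6]{Gub}.

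The push-forward of $\bar{\mathcal P}_\phi^2$ to either factor is $-\bar\Theta_{\phi^2}$. Since $g_C,g_Z\ge0$, we obtain
\begin{equation}\label{eq:DD}
\sum m_i(\bar D^2|C_i)\ge(\bar L+c)\bar D^2=-ab\big((a+b)\Tr(\omega\phi^2)+2gc\big)\ge-ab\,\tilde O(a+N\kappa_0^3U).
\end{equation}

Near the product of the discs, the metric on $Z$ is a canonical toric metric. So $c_1(\bar Z)^2$ is $-ab$ times a probability measure on the distinguished boundary, where $g_Z=0$. Restricting to $Z$ gives
\[
\bar Z^3=ab(a\alpha_x+b\alpha_y),\qquad\bar L\bar Z^2=-ab\big(h_{\bar L}(x,y)+O(aN^{-6})\big).
\]
Hence
\begin{equation}\label{eq:ZZ}
\sum m_i(\bar Z^2|C_i)\ge(\bar L+c-\kappa\bar Z)\bar Z^2\ge-O(ab\,\kappa U).
\end{equation}

If $C_i$ is not a fibre, the norm of $\bar{\mathcal P}_\phi$ from $C_i$ to either factor is $\bar\Theta_{\phi S_i}$ plus a flat bundle of height zero at the cusps. So for every $i$,
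\begin{equation}\label{eq:mixed}
(\bar D\bar L|C_i)=\frac{a+b}N\,p'_i,\qquad(\bar D\bar Z|C_i)=e_i\varrho U+r_i,\qquad(\bar L\bar Z|C_i)=e_ih_{\bar L}(x,y)+r'_i.
\end{equation}
Here $r_i$ and $r'_i$ are the integrals of $g_Z$ over $C_i$ against $c_1(\bar D)$ and $c_1(\bar L)$. The curve $C$ has degrees $b$ and $a$ over the two factors, and $\|\phi\|_\infty\le\sqrt g$. So \eqref{eq:discs} gives $\sum m_i(|r_i|+|r'_i|)\ll a^2bN^{-5}$.

\emph{Step 5: the Hodge index theorem.} Put $t=N^{-\delta/4}$, $\bar M=\bar D+t\bar Z$ and $\nu_i=(p_i+te_i)/n_i\lesssim N$. The bundle $\bar M-\nu_i\bar L$ has degree zero on $C_i$, so its arithmetic self-intersection there is non-positive. As $\bar L$ is nef,
\[
\sum m_i(\bar M^2|C_i)\le2\sum m_i\nu_i(\bar M\bar L|C_i).
\]
Insert \eqref{eq:mixed} on the right. The terms $r'_i$ are negligible. By \eqref{eq:light}, the four remaining sums satisfy
\begin{align*}
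\frac aN\sum\frac{m_i|p_ip'_i|}{n_i}&\lesssim a^2bK,&\frac aN\sum\frac{m_ie_i|p'_i|}{n_i}&\lesssim a^2b\,\kappa,\\
\frac UN\sum\frac{m_ie_i|p_i|}{n_i}&\lesssim abU\sqrt{\kappa K/N},&\frac UN\sum\frac{m_ie_i^2}{n_i}&\le\frac{ab\,\kappa U}N.
\end{align*}
We have $U\asymp aA_x\gg aN^{1/2+\delta}$ and $\kappa\ge\kappa_0$. So each of these, and also the bound in \eqref{eq:DD}, is $\lesssim N^{-\delta/2}ab\,\kappa U$. Use \eqref{eq:DD}, \eqref{eq:ZZ} and \eqref{eq:mixed} on the left, and divide by $ab\,\kappa U$. We find $2t\varrho\le\tilde O(t^2+N^{-\delta/2})$, which proves the proposition.
\end{proof}

\begin{lemma}\label{lem:equi}
If $x$ is large, then $\|\gamma_{xx}-1\|\ll\eta$. If moreover $y\in Hx$ is large and $m=\deg H\le\eta^{-1/2}$, then $\|\gamma_{xy}-H/m\|\ll\eta^{1/2}$.
\end{lemma}

\begin{proof}
Add $H_1$ to the set $\mathcal H$ for the pair $(x,x)$, and let $V$ be the orthogonal projection of $\gamma_{xx}-1$ to its span. By Lemma \ref{lem:thin} and Proposition \ref{prop:heights}(c),
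\[
[V]^2\ll\E V^2=\E((\gamma_{xx}-1)V)\lesssim N^{1/4}A_x^{-1/2}[V].
\]
So $[V]\ll\eta$, which gives the first claim.

Now let $V=\sum v_{H'}H'$ be any thin effective combination. By \eqref{eq:mumford}, each of the $m$ points $y'\in Hx$ satisfies $\langle x,Vy'\rangle/A_x\le v_H+O(\eta[V])$. The sum of the left sides is $\E(\gamma_{xx}HV)=mv_H+O(m\eta[V])$. Therefore
\[
\langle x,Vy\rangle/A_x=\E(VH/m)+O(m\eta[V]).
\]
Separating signs extends this to all thin $V$. Add $H$ to the set $\mathcal H$ for $(x,y)$, and take for $V$ the projection of $\sqrt{A_y/A_x}\,\gamma_{xy}-H/m$ to its span. Since $A_y=A_x+O(\log N)$, the second claim follows.
\end{proof}

\begin{lemma}\label{lem:bessel}
Fix $k$. Along a sequence of levels, let $x_0,\dots,x_k$ be large points whose mutual distances tend to infinity, with $A_{x_i}\le2A_{x_0}$. Then
\[
\sum_{i=1}^k\|1_+\gamma_{x_0x_i}\|^2\le\tfrac12+o(1).
\]
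\end{lemma}

\begin{proof}
Write $A_i=A_{x_i}$. Enlarge the set $\mathcal H$ for $(x_0,x_i)$ so that it is stable under $w$. Let $S_i$ be the projection of $1_+\gamma_{x_0x_i}$ to its span. By Lemma \ref{lem:thin}, the curves in $\mathcal H$ are linearly independent as functions, so $S_i$ is $w$-invariant as a formal sum. We must show that $\sigma^2=\sum[S_i]^2$ is at most $\frac12+o(1)$.

Write $S_i=P_i-R_i$, with $P_i,R_i$ effective and of disjoint supports. Both have degree $O(N^{1/2-\delta/8}\sigma\sqrt{A_i/A_0})$. Lemma \ref{lem:thin}, \eqref{eq:mumford} and \eqref{eq:tree} give
\[
[P_i]^2+o(\sigma^2)=\E(S_iP_i)=\E(\gamma_{x_0x_i}P_i)\le o(\sigma).
\]
So $\sum[R_i]^2=\sigma^2+o(1+\sigma^2)$. The vector $u=\sum R_ix_i/\sqrt{A_i}$ therefore satisfies
\[
-\frac{\langle u,x_0\rangle}{\sqrt{A_0}}=-\sum\E(S_iR_i)=\sigma^2+o(1+\sigma^2),\qquad|u|^2\le\sigma^2+o(1+\sigma^2),
\]
the latter again by \eqref{eq:mumford} and \eqref{eq:tree}. Now $u$ is $w$-invariant, and $|1_+x_0|^2=(\frac12+o(1))A_0$ by Lemma \ref{lem:equi}. Cauchy--Schwarz finishes the proof.
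\end{proof}

For a large point $P$ of $X_0^+(N)$, let $O_P\subset X$ be the set of lifts of its conjugates, and fix $x\in O_P$. Put
\[
z_P=A_x^{-1/2}\sum_{y\in O_P}y\ \in J(\Q)\otimes\R,\qquad\gamma_{PQ}(f)=g\langle z_P,z_Q\rangle_f.
\]
The vector $z_Q$ is invariant under Galois and under $w$. So, with scalar factors $1+o(1)$,
\begin{equation}\label{eq:orbit}
\gamma_{PQ}=|O_P|\sum_{y\in O_Q}(1+o(1))\,1_+\gamma_{xy},\qquad0\le\gamma_{PP}\ll\sum_{y\in O_P}\gamma_{yy}.
\end{equation}

\begin{lemma}\label{lem:mass}
For large $P$ we have $\E(1_{\mathcal R}\gamma_{PP})\gg1$.
\end{lemma}

\begin{proof}
Let $V$ be a fixed polynomial in finitely many $T_\ell$. We first show that for $y\in O_P$,
\begin{equation}\label{eq:WV}
|\E(\gamma_{xy}WV)|\lesssim m(x,y)^{-1/2}+N^{-1/5}.
\end{equation}
If $wf=f$, then $L'(f,1)=2\sum_n\frac{a_n(f)}n\int_1^\infty e^{-2\pi nt/\sqrt N}\frac{dt}t$. So, up to $O(N^{-10})$, the function $WV$ is a combination of Hecke curves with $n\le N^{4/5}$ and coefficients $\lesssim1/n$.

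Such an $f$ also satisfies $f(i/B)=-(B^2/N)f(iB/N)$. Hence
\[
\rho_B=(1+w)\sum_n\Big(e^{-2\pi n/B}+\frac{B^2}Ne^{-2\pi nB/N}\Big)T_n
\]
is the zero function. Let $\rho=N^{-1/4}\rho_{\sqrt N}+\sum_B\rho_B/B$, where $B$ runs over the numbers $2^r\sqrt N\le2N^{4/5}$ with $r\ge0$. Truncate $\rho$ at $n\le N^{9/10}$, and substitute $T_n=\sum_{e^2\mid n}H_{n/e^2}$. The result is effective, has degree $O(N^{4/5})$, and is $O(N^{-10})$ as a function. Its coefficients are $O(n^{-1/2})$, and they are $\gg1/n$ for $n\le N^{4/5}$. Applying \eqref{eq:mumford} to the effective combinations $N^\varepsilon\rho\pm WV$ gives \eqref{eq:WV}.

Suppose now that $\E(1_{\mathcal R}\gamma_{PP})\to0$ along a sequence. Then $\|1_{\mathcal R}\gamma_{PP}\|\to0$, by \eqref{eq:orbit} and Lemma \ref{lem:equi}. So $\E(\gamma_{PP}WV)\to0$. Pass to a subsequence on which $|O_P|$ is constant, and each $y\in O_P$ either lies in $H_nx\cup wH_nx$ for a fixed $n$ or has $m(x,y)\to\infty$. Let $\Phi$ be the sum of $H_n/\deg H_n$ over the points $y$ of the first kind, which include $x$. It is a fixed non-zero polynomial in the $T_\ell$. Lemma \ref{lem:equi} and \eqref{eq:WV} show that $\E(\Phi WV)\to0$ for every fixed $V$.

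The eigenvalues of finitely many $T_\ell$ equidistribute for a product of Plancherel measures \cite{Ser}, and the zero set of $\Phi$ has measure zero. So we can choose $V$ to make $\limsup\|1-\Phi V\|$ as small as we like. Since $\|W\|\ll1$, this gives $\E W\to0$, contrary to (R).
\end{proof}

\section{Points of small height}\label{sec:small}

A small point has integral $j$-invariants $j,j'$. Indeed, if $v(j)<0$, the Tate curve gives $v(j')=N^{\pm1}v(j)$, and the height is $\gg N$. By (I), the height of a small point is $\gg\sqrt N$. Also, lifts of small points are determined by their $j$-invariants. Two such lifts $(E,C_1)\neq(E,C_2)$ would give a cyclic isogeny $E/C_1\to E/C_2$ of degree $N^2$, contrary to (I).

Put $F(z)={}_2F_1(\frac1{12},\frac5{12};1;1728z)\in\Z[[z]]$ and $Y(z)=(F,z\,dF/dz)$. Near the cusp, for $z=1/j(\tau)$, the classical identities of Fricke and Ramanujan give
\begin{equation}\label{eq:fricke}
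E_4^{1/4}=F,\qquad E_2/F=\sqrt{1-1728z}\,\Big(F+12z\frac{dF}{dz}\Big).
\end{equation}

\begin{lemma}\label{lem:pi}
A small totally real point has a conjugate whose $j$-invariants satisfy
\[
N^{1/2-\delta}\ll\log|j|,\ \log|j'|\ll N^{1/2+\delta},\qquad\frac1\pi=\mathcal B\big(Y(1/j),Y(1/j')\big).
\]
Here $\mathcal B$ is a bilinear form with algebraic coefficients of degree $O(1)$ and height $O(N^{1/2+\delta})$.
\end{lemma}

\begin{proof}
The upper bounds follow from the height bound. As $j$ is integral, we can choose a lift $x$ of a conjugate with $\log|j|\ge h(x)\gg\sqrt N$. Its complex conjugate is $wx$ or $x$. In the first case $|j'|=|j|$. In the second case the isogeny is defined over $\R$, so it multiplies the ratio $r$ of the real and imaginary periods by $N^{\pm1}$. Since $1+\log^+|j|\asymp\max(r,1/r)$, we get $\log|j|\,(1+\log^+|j'|)\gg N$. This gives the lower bounds.

Let $\tau,\tau'$ be the reduced periods, with $\tau'=(a\tau+b)/(c\tau+e)$ and $ae-bc=N$. The bounds on their imaginary parts give $0<|c|\le N$. Define
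\[
\alpha=\frac{F(1/j')}{(c\tau+e)F(1/j)},\qquad\alpha'=\frac1{F(1/j)^2}\Big(\frac{NE_2(\tau')}{(c\tau+e)^2}-E_2(\tau)+\frac{6ic}{\pi(c\tau+e)}\Big).
\]
Then $\alpha^{12}j/j'$ and $\alpha'^6j$ are the values at $x$ of the modular functions $\Delta(N\tau)/\Delta(\tau)$ and $(NE_2(N\tau)-E_2(\tau))^6/\Delta(\tau)$. By their $q$-expansions, these functions are defined over $\Q$, become integral over $\Z[j]$ after multiplication by $N^{12}$, and are bounded by $N^{O(1)}\max(1,|j|)$. So $\alpha,\alpha'$ have degree $O(1)$ and height $O(N^{1/2+\delta})$. Eliminating $c\tau+e$ gives
\[
\frac{6ic}\pi=\frac{\alpha'}\alpha F(1/j)F(1/j')+\frac1\alpha\,\frac{E_2(\tau)}{F(1/j)}F(1/j')-N\alpha F(1/j)\frac{E_2(\tau')}{F(1/j')}.
\]
Now use \eqref{eq:fricke}.
\end{proof}

\begin{proposition}\label{prop:runge}
There is an absolute $\theta>0$ with the following property. Let $z_1,\dots,z_4$ and the coefficients of two non-zero bilinear forms $\mathcal B_1,\mathcal B_2$ be algebraic numbers of degree $O(1)$ and height at most $h$. Suppose that $0<|z_i|\le\exp(-h^{1-\theta})$ and that
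\[
\Lambda=\mathcal B_1(Y(z_1),Y(z_2))-\mathcal B_2(Y(z_3),Y(z_4))
\]
vanishes. If $h$ is large, then two of the four curves with $j$-invariants $1/z_i$ are joined by a cyclic isogeny of degree at most $h^{1/10}$.
\end{proposition}

\begin{proof}
Let $\zeta\in\overline\Q^{12}$ consist of the $z_i$ and the eight coefficients. We regard $\Lambda$ as a function of these twelve coordinates. The \emph{size} of an integer polynomial is the larger of its degree and the logarithm of the sum of the absolute values of its coefficients.

\emph{Step 1: a variety on which $\zeta$ behaves generically.} Call a subfamily of the coordinates of $\zeta$ \emph{$B$-independent} if no non-zero polynomial of size at most $B$ vanishes on it. Let $C$ be a large absolute constant. Among the numbers $h^{\theta C^r}$ with $0\le r\le2^{12}$ there is one, say $B$, such that $B$-independence implies $B^C$-independence. Choose $\theta$ so small that $B^C\le h^{1/10}$. Below, all exponents in $B^{O(1)}$ are absolute and independent of $C$, and $C$ is taken larger than all of them.

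Let $t=(t_1,\dots,t_r)$ be a maximal $B$-independent subfamily. Each other coordinate $\zeta_k$ satisfies $P_k(t,\zeta_k)=0$ for an irreducible $P_k(T,X_k)$ of size $O(B)$. Its leading coefficient and discriminant in $X_k$ have size $B^{O(1)}$, so they do not vanish at $t$. By Liouville's inequality and Rouch\'e's theorem, $\zeta$ extends to a holomorphic solution $\zeta(T)$ on a polydisc of radius $\exp(-B^{O(1)}h)$ about $t$, with $|\zeta(T)-\zeta|\le e^{-h}$. The Zariski closure $V$ of its image has degree $B^{O(1)}$, by B\'ezout's theorem.

If a polynomial $R$ of size $B^{O(1)}$ is not identically zero on $V$, then $R(\zeta)\ne0$. Indeed, taking resultants gives an equation of size $B^{O(1)}$ for $R(\zeta(T))$ over $\Z[T]$. We may assume that its constant term is non-zero, and then that term does not vanish at $t$.

No $z_i$ is constant on $V$. Otherwise it would be a root of a non-zero coefficient of its polynomial $P_k$, viewed as a polynomial in $T$. That would give $|z_i|\ge e^{-O(B)}$, which is false. If a modular equation of level $m$ holds identically on $V$ between two of the $1/z_i$, then $m\le\deg V\le h^{1/10}$ and we are done. Assume that none holds.

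\emph{Step 2: $\Lambda$ is not too small near $t$.} The four elliptic curves over $\C(V)$ are non-isotrivial and pairwise non-isogenous. So their connected algebraic monodromy group is $\mathrm{SL}_2^4$, for example by \cite{An92}. Up to an algebraic factor, $F(z_i)$ is a period of the $i$-th curve. Hence the differential system satisfied by
\[
\mathbf Y=\big(Y(z_1)\otimes Y(z_2),\ Y(z_3)\otimes Y(z_4)\big)
\]
is a sum of two non-isomorphic irreducible systems. Write $\partial_T^\alpha\Lambda=\ell_\alpha\cdot\mathbf Y$ using this system. Both components of $\ell_0$ are non-zero, so the $\ell_\alpha$ with $|\alpha|\le7$ span $\C(V)^8$.

Their entries are quotients of polynomials of size $B^{O(1)}$. By Step 1, some $8\times8$ minor is non-zero at $\zeta$. One entry of $\mathbf Y$ is close to $1$. So Cramer's rule and Liouville's inequality give $|\partial_T^\alpha\Lambda(t)|\ge\exp(-B^{O(1)}h)$ for some $|\alpha|\le7$.

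Restrict $\Lambda$ to a complex line through $t$ on which the derivative of order $|\alpha|$ satisfies such a bound. Choose a circle about $t$ on this line, of sufficiently small radius $\exp(-B^{O(1)}h)$, whose distance from the roots of the Taylor polynomial of order $|\alpha|$ is at least a fixed fraction of its radius. On this circle the Taylor polynomial dominates the remainder. So $|\Lambda|\ge e^{-\nu h}$ there, with $1\le\nu=B^{O(1)}$.

\emph{Step 3: an auxiliary function.} Let $k\le L$ be integers and put $M=B^2L$. Let $\Lambda_i$ be the integer polynomial obtained from $\Lambda^i$ by keeping the terms of degree less than $M$ in $z_1,\dots,z_4$. We seek $Q_0,\dots,Q_k\in\Z[T]$ of degree at most $L$, not all zero, with $\sum Q_i\Lambda_i=0$ on $V$.

Multiply by the $2M$-th powers of the leading coefficients of the defining polynomials from Step 1, and reduce modulo those polynomials. This leaves $B^{O(1)}L^r$ linear equations, with an exponent independent of $k$ and $L$. There are $\gg kL^r$ unknowns. Choose $k=B^{O(1)}$ so that there are twice as many unknowns as equations, and put $L=\lceil k\nu\rceil$. Siegel's lemma gives $Q_i$ of size $B^{O(1)}$.

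On the polydisc, $|z_i|\le2e^{-h/B}$ and all coordinates are at most $e^{O(h)}$. Hence
\[
\Big|\sum Q_i\Lambda^i\Big|=\Big|\sum Q_i(\Lambda^i-\Lambda_i)\Big|\le\exp\big(O(Lh+M)-Mh/B\big)\le e^{-BLh/2}.
\]
Let $i$ be least with $Q_i\ne0$. Divide by $\Lambda^i$ and apply the maximum principle on the circle of Step 2. Since $\Lambda(t)=0$, we get $|Q_i(t)|\le\exp(k\nu h-BLh/2)\le e^{-BLh/3}$. But $Q_i(t)\ne0$ by independence, so Liouville's inequality gives $|Q_i(t)|\ge e^{-O(Lh)}$. This is a contradiction.
\end{proof}

For the rest of this section, $\delta$ is a sufficiently small absolute constant.

\begin{proposition}\label{prop:small}
The number of small totally real points on $X_0^+(N)$ is $O(1)$. If two large prime levels $N<N'$ both have such points, then $N'>N^{1+\delta}$.
\end{proposition}

\begin{proof}
Take such points of levels $N\le N'\le N^{1+\delta}$, conjugated as in Lemma \ref{lem:pi}. Equate their two expressions for $1/\pi$ and apply Proposition \ref{prop:runge}. The two curves of one point have no isogeny of degree below $N$ between them. Therefore:
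\begin{itemize}
\item[$(*)$] a curve of the first point is joined to a curve of the second by a cyclic isogeny of degree at most $N^{1/10}$.
\end{itemize}
If $N\ne N'$, the other two curves are joined by a cyclic isogeny of degree at least $NN'$. This contradicts (I), and proves the second assertion.

Fix a small totally real point $P_0$ of level $N$. By $(*)$, every other such point has a lift whose curve is joined, in degree at most $N^{1/10}$, to one of the at most $2d$ curves of the conjugates of $P_0$. After conjugating, we may assume that this lift satisfies $\log|j|\ge h(j)$.

Take two such lifts attached to the same curve, with reduced periods $\tau_1,\tau_2$. They are joined by a cyclic isogeny of degree $m\le N^{1/5}$. Both imaginary parts are $\gg\sqrt N$, so $\tau_2=(a\tau_1+b)/e$ with $ae=m$. The isogeny factors through the curve with period $a\tau_1$. The $j$-invariant of that curve has bounded degree, and its height is $O(\operatorname{Im}\tau_i)$ for $i=1,2$. Since $\operatorname{Im}(a\tau_1)=a\operatorname{Im}\tau_1=e\operatorname{Im}\tau_2$, we get $a,e\ll1$. So only boundedly many $j$-invariants occur, and they determine the lifts.
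\end{proof}

\begin{proposition}\label{prop:one}
There is at most one small rational point on $X_0^+(N)$.
\end{proposition}

\begin{proof}
Suppose that there are two. By Mazur's theorem \cite{Maz}, the curves $E,E'$ of the first are conjugate over a quadratic field $K$. The isogeny in $(*)$ has degree greater than $1$, because the points are distinct. The second point has the same quadratic field, since otherwise conjugating that isogeny would join $E$ to $E'$ in degree at most $N^{1/5}$. So $E$ has an isogeny of prime degree $\ell\le N^{1/10}$ to a curve $\tilde E$ over $K$. Let $\tilde E'$ be its conjugate.

Let $y,y',\tilde y,\tilde y'$ be the imaginary parts of the reduced periods. By Lemma \ref{lem:pi}, $y$ and $y'$ are much larger than $\ell$. So $\tilde y=\ell^{\pm1}y$ and $\tilde y'=\ell^{\pm1}y'$. Put
\[
\psi(E)=\log(y^6|\Delta(\tau)|)=6\log y-2\pi y-24\operatorname{Re}q+O(|q|^2).
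\]
If two of our curves are joined by a cyclic isogeny of degree $n$, their values of $\psi$ differ by $\log|u/n^6|$. Here $u\in\mathcal O_K$ is a value of the modular unit $\Delta(\tau)/\Delta(n\tau)$, and it divides $n^{12}$. Taking the norm for $n=\ell$ gives
\begin{equation}\label{eq:norm}
\psi(E)+\psi(E')-\psi(\tilde E)-\psi(\tilde E')=k\log\ell,\qquad k\in\Z,\quad|k|\le12.
\end{equation}
So the two exponents $\pm1$ are opposite. In particular $K$ is real. Say $\tilde y=\ell y$ and $y'=\ell\tilde y'$. With $\epsilon=\exp(-N^{1/3})$, equation \eqref{eq:norm} becomes
\begin{equation}\label{eq:linear}
2\pi(\ell-1)(y-\tilde y')=k\log\ell+O(\epsilon).
\end{equation}
Hence $\ell\ll y'/y\ll N^{2\delta}$. The number $u_0=\exp(\psi(E)-\psi(\tilde E'))$ lies in $K$, has height $O(\log N)$, and satisfies
\[
u_0=(y/\tilde y')^6\,\ell^{-k/(\ell-1)}(1+O(\epsilon)).
\]

Suppose that $k\ne0$. In the notation of Lemma \ref{lem:pi}, $(c\tau+e)(c\tau'-a)=-N$, and the real parts of $\tau,\tau'$ lie in $\frac12\Z$. So $yy'$, and hence $y\tilde y'$, is rational of height $O(\log N)$. It follows that $y-\tilde y'$ is within $O(N\epsilon)$ of an algebraic number of degree $O(\ell)$ and height $O(\log N)$. Then \eqref{eq:linear} gives a linear form in $\pi$ and $\log\ell$ of size $O(N^2\epsilon)$, which is non-zero by the Gelfond--Schneider theorem. Baker's theorem \cite{Bak} bounds it below by $\exp(-(\ell\log N)^{O(1)})$. This is a contradiction for small $\delta$.

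Suppose that $k=0$. Liouville's inequality gives $u_0=1$. So $\psi(E)=\psi(\tilde E')$, and $\psi(E')=\psi(\tilde E)$ by \eqref{eq:norm}. The second equality gives $y-\tilde y'=O(e^{-2\pi\ell y})$. The first then forces the real parameters $q$ of $E$ and $\tilde E'$ to have the same sign. For a fixed sign, $\psi$ is strictly monotonic in large $y$, so $E\cong\tilde E'$. These curves are joined by a cyclic isogeny of degree $N\ell$, so $E$ has CM, a contradiction.
\end{proof}

\section{Results}\label{sec:results}

\subsection{Points of bounded degree}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We may assume that $\delta\le1/100$. Small points have integral $j$-invariants, so we must bound the number of large points. Suppose that it is unbounded along a sequence of levels, and fix $k$. The number of points within distance $m$ of a given point is bounded in terms of $m$. So we can choose large points $P_1,\dots,P_k$, in order of increasing height, such that the distances between the sets $O_{P_i}$ tend to infinity.

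For each $i$, apply Lemma \ref{lem:bessel} to a point $x\in O_{P_i}$ and, for each $r<i$, a point $y\in O_{P_r}$ that maximizes $\|1_+\gamma_{xy}\|$. With \eqref{eq:orbit} and Lemma \ref{lem:equi}, this gives $\sum_{r\le i}\|\gamma_{P_iP_r}\|^2\ll1$, with a constant independent of $k$. By (R), we have $\gamma_{P_iP_r}^2=\gamma_{P_iP_i}\gamma_{P_rP_r}$ on $\mathcal R$. So Lemma \ref{lem:mass} gives
\[
k^2\ll\Big(\sum_i\E(1_{\mathcal R}\gamma_{P_iP_i})\Big)^2\le\E\Big(1_{\mathcal R}\Big(\sum_i\gamma_{P_iP_i}\Big)^2\Big)\le\sum_{i,r}\|\gamma_{P_iP_r}\|^2\ll k.
\]
This is false for large $k$.

Now let $d=1$, and let $x,y$ lift distinct large rational points. Then $x+wx$ and $y+wy$ lie in $J(\Q)\otimes\R$. So $\gamma_{xy}^2=\gamma_{xx}\gamma_{yy}$ on $\mathcal R$, and Lemma \ref{lem:equi} gives
\[
\|1_{\mathcal R}\gamma_{xy}\|^2=\E1_{\mathcal R}+o(1)\ge\tfrac{19}{54}-o(1).
\]
If $m(x,y)$ stayed bounded, Lemma \ref{lem:equi} and the bound $\lambda(H)\le2\sqrt2/3$ would make the left side at most $\frac89\E1_{\mathcal R}+o(1)$. So $m(x,y)\to\infty$. If there were three large rational points for infinitely many $N$, Lemma \ref{lem:bessel} would give $2\cdot\frac{19}{54}\le\frac12$, which is false.
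\end{proof}

\subsection{Rational and totally real points}

Fix $\delta$ as in Propositions \ref{prop:small} and \ref{prop:one}.

\begin{proof}[Proof of Theorem \ref{thm:Q}]
There are at most two large rational points, by the preceding proof, and at most one small one, by Proposition \ref{prop:one}. By Proposition \ref{prop:small}, only $O(\log\log x)$ primes up to $x$ have a small one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Theorem \ref{thm:large} and Proposition \ref{prop:small} bound the number of exceptional points. There are finitely many singular moduli of degree at most $2d$. For large $N$, an $N$-isogeny between two of the corresponding curves is given by an ideal of norm $N$, and each order has at most two such ideals. So the number of CM points is bounded as well, and there is only one cusp.
\end{proof}

\end{document}
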